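# Naked singularities in asymptotically de Sitter dust collapse without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that naked curvature singularities form from an open set of smooth initial data for the Einstein-dust equations with a cosmological constant. No symmetry is assumed: the set contains Tolman-Bondi-de Sitter data together with all their sufficiently small perturbations. The singularity is of shell-crossing type and occupies a spacelike two-sphere. It emits a Cauchy horizon across which the metric extends with any prescribed finite number of derivatives. For $\Lambda>0$ and a bounded cloud, it is visible from future infinity, again for an open set of data. The Weyl scalar diverges as $4/3$ times the square of the Ricci scalar.

## I. INTRODUCTION

Gravitational collapse produces singularities, and the predictive power of general relativity depends on whether they can be seen. Weak cosmic censorship asserts that they are hidden from distant observers. Strong cosmic censorship asserts that they are hidden from all observers, or that the maximal Cauchy development is inextendible [1]. Both conjectures concern generic initial data. A counterexample therefore has to survive every small perturbation, including those that break its symmetry.

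Dust is the best understood test case. In spherical symmetry the following is known: (i) shell crossings can be globally naked [2]; (ii) so can the central singularity, for an open set of spherical data [3,4]; (iii) for $\Lambda>0$, Gonçalves [5] and Deshingkar *et al.* [6] found the central singularity to be locally naked for generic marginally bound data; (iv) nondegenerate shell crossings can be continued as thin shells, as Smith has recently shown [7].

In all of these results, "generic" refers to one or two functions of the radius. Naked singularities also occur in the Szekeres solutions [8], which have no Killing vectors but are again specified by functions of one variable. General perturbations have been studied in linear theory, where the Cauchy horizon of the central singularity shows signs of instability [9]. To our knowledge, no naked singularity of dust has been proved stable under general nonlinear perturbations.

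Is the genericity found in [5] then an artifact of symmetry, or does dust form naked singularities from an open set of unrestricted data? If it does, can they be seen from infinity? We show that such an open set exists and that they can. Our singularities are shell crossings, and we make no claim about the stability of the central singularity.

The difficulty is that the density diverges and drives gravitational waves, which cross the slower dust and act back on it. From the theory of shocks [10,11] we take the strategy of proving regularity in coordinates adapted to the collapsing characteristics, while letting the highest-order estimates degenerate. From Hadžić and Speck [12] we take the use of one derivative along the flow, followed by an elliptic estimate. We add two ingredients. The first subtracts from each derivative of the metric its singular part, in the spirit of Hadamard's jump relations. The second is a weighted inequality valid up to the Cauchy horizon. Together they make the degeneration independent of the number of derivatives.

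Section II describes the data and the equations. Section III proves that the singularity forms and is locally naked. Section IV treats global visibility, Sec. V the curvature, and Sec. VI the scope of the results. We set $G=c=1$.

## II. TOLMAN-BONDI-DE SITTER DATA AND THEIR NEIGHBORS

The field equations are
$$R_{\alpha\beta}=8\pi\rho\left(u_\alpha u_\beta+\tfrac12g_{\alpha\beta}\right)+\Lambda g_{\alpha\beta},\qquad u^\beta u^\alpha{}_{;\beta}=0,\qquad(\rho u^\alpha)_{;\alpha}=0.\tag{1}$$
Initial data consist of a metric $\bar g$, a second fundamental form $K$, a density $\rho\ge0$ and a velocity $v$, all smooth and satisfying the constraints. The values of $v$ off the support of $\rho$ are auxiliary. We write $M$ for the maximal Cauchy development [13,14].

We assume that the initial slice contains a coordinate annulus $\mathcal A=\{2\le r\le18\}$, where $r=|x|$. Fix a cutoff $\chi(r)$ supported in $(2,18)$, equal to $1$ on $[3,17]$, with $0\le\chi\le1$ and $|\chi'|\le2$. On $\mathcal A$, our data will be close to the reference data
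$$(\bar g,K,\rho,v)=(\delta,0,0,V\partial_r),\qquad V=-\kappa\chi(r)\left[1+\tanh\frac{r-10}{\kappa}\right],\quad\kappa=\frac1{100}.\tag{2}$$
We also take $|\Lambda|$ small, which is only a choice of the unit of length.

There are Tolman-Bondi-de Sitter data of this kind. For $\Lambda>0$, choose a small spherical function $E\ge0$ of compact support. Set $\bar g=\delta$, $v=V\partial_r$ and $\rho=E(1-V^2)$. With $K$ positive for expansion, the constraints are solved by
$$K^\theta_\theta=\sqrt{\frac{2\mathsf m}{r^3}+\frac\Lambda3},\qquad K^r_r=(rK^\theta_\theta)'-4\pi rEV,\qquad\mathsf m'=4\pi r^2E\,(1+rVK^\theta_\theta),\tag{3}$$
with $\mathsf m(0)=0$. These data tend to (2) on $\mathcal A$ if first $E\to0$ and then $\Lambda\to0$. For $\Lambda\le0$ one may use instead $\bar g^{rr}=1-2\mathsf m/r-\Lambda r^2/3$, $K^\theta_\theta=0$, $K^r_r=-4\pi rEv_r$, $\mathsf m'=4\pi r^2E$ and $\rho=E(1-|v|^2)$.

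Nearby data without symmetry are plentiful. For example, where $\rho>0$ one may perturb $\bar g$ and $K$ freely and read off $\rho$ and $v$ from the constraints.

We use wave coordinates $(t,x)$, with unit lapse and zero shift at $t=0$, and write $g=\eta+h$. Equations (1) reduce to a hyperbolic system whose causal cone is the light cone. We rely on its standard local theory, which allows $\rho$ to vanish [12,14]:

- Solutions exist for a time controlled by a fixed Sobolev norm of the data, and depend continuously on the data over compact time intervals.
- They are unique in domains of dependence, and smooth there if the data are smooth.
- They solve (1) in the domain of dependence of any region where the constraints and the gauge condition hold initially.

To localize the problem, multiply the initial values of $h$, $\partial_th$, $\rho$ and $v-V\partial_r$ by $\chi$, and replace $\Lambda$ by $\chi\Lambda$. The reduced system is then posed on $\mathbb R^3$.

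By a *development* we mean a smooth solution with $|h|\le10^{-3}$ on a relatively open set $\{0\le t<f(x)\}$, $f\le2$, for which $t=0$ is a Cauchy surface. Coordinate light speeds then lie between $0.9$ and $1.1$. Thus $f$ is $2$-Lipschitz and the solution is trivial for $r\ge21$. As usual, developments agree on their overlaps, so there is a largest one, $\Omega$. Its intersection with
$$\mathcal D=\{0\le t<2,\ |r-10|<7-2t\}$$
is unaffected by the cutoffs and is part of $M$.

Let $x=X(t,z)$ be the flow line starting at $z$, and put
$$X^0=t,\qquad a=|z|,\qquad J=\det(\partial X/\partial z)>0.$$
Throughout, $\partial$ denotes partial derivatives in $(t,x)$, and $\nabla$ denotes partial derivatives in the comoving coordinates $(t,z)$. The derivative along the flow is $D=\partial_t+v^i\partial_i$. Conservation of mass gives
$$\rho\,u^0\sqrt{-g}\;J=\mu(z),\tag{4}$$
where $\mu$ is fixed by the data.

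We next put the wave equations in first-order form. Let $e_0,\dots,e_3$ be an orthonormal frame depending smoothly on $h$ and equal to the coordinate frame at $h=0$. With the Pauli matrices $\sigma^i$, define
$$A^\alpha=e_0^\alpha+\sigma^ie_i^\alpha,\qquad\bar A^\alpha=e_0^\alpha-\sigma^ie_i^\alpha,\qquad P=A^\alpha\partial_\alpha.$$
The Hermitian matrix $A^\alpha n_\alpha$ is invertible if $n$ is not null. It is nonnegative if $n$ is causal with $n(e_0)>0$. Moreover, $A^{(\alpha}\bar A^{\beta)}=-g^{\alpha\beta}$.

For each component of $h$, set $\psi=\bar A^\alpha\partial_\alpha h$. Then $\partial_\alpha h=\lambda_\alpha(h)\psi$, with $\lambda_\alpha$ a real-linear map. The reduced Einstein equations and the geodesic equation give
$$P\psi=F_0+\frac{G_0}{J},\qquad D^2X=\Gamma(h,DX)\,\psi.\tag{5}$$
Here $F_0$ is a quadratic form in $\psi$ plus a multiple of $\chi\Lambda$, with coefficients smooth in $h$. The source $G_0$ is $\mu$ times a smooth function of $(h,DX)$.

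The data (2) with $\Lambda=0$ give $h=0$ and the flow $X_{\rm ref}=z+tV(a)z/a$. Its Jacobian first vanishes at $t=1$, $a=10$. We measure the deviation from this solution by
$$Y=(h,\ \psi,\ X-X_{\rm ref},\ DX-DX_{\rm ref}),\qquad|Y|_j=\sum_{i\le j}|\nabla^iY|.$$
Given $N$ and $\epsilon>0$, continuous dependence provides $\Lambda_0>0$ and an open neighborhood $\mathcal U$ of (2) in $C^\infty(\mathcal A)$ with the following property. For data in $\mathcal U$ and $|\Lambda|<\Lambda_0$, the set $\Omega$ contains $\{t\le1/2\}$ and
$$|\Lambda|+\|\mu\|_{C^N}+\sup_{t\le1/2}|Y|_{N+1}\le\epsilon.\tag{6}$$

## III. EXISTENCE AND GENERICITY OF SINGULARITIES

Our main task is to prove that
$$|Y|_m\le C_N\,\epsilon\quad\text{on all of }\Omega,\qquad m=N-2p-4.\tag{7}$$
The integer $p$ is fixed in Sec. III B and does not depend on $N$. We then choose $N$ even and so large that $m\ge N/2+5$, and finally choose $\epsilon$ small. The constants $c,C>0$ are independent of $p$, $N$ and $\epsilon$. Any dependence on $p$ or $N$ is shown by a subscript. All estimates refer to $r\le21$.

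Fix $q\in\Omega$ and $s\in[1/2,2)$. Let $\mathcal B$ be the union of the slab $\{0\le t\le1/2\}$ and the part $t\le s$ of the causal past of $q$. It has the form $\{0\le t\le f_{\mathcal B}(x)\}$, where $f_{\mathcal B}$ is $2$-Lipschitz and has achronal graph. Put $d=f_{\mathcal B}(x)-t$. Until the end of Sec. III D we assume
$$|Y|_m\le\epsilon^{1/2}\quad\text{on }\mathcal B.\tag{8}$$
It follows at once that
$$|v|\le0.03,\quad-1.1\le Dd\le-0.9,\quad|\partial A|\le C\epsilon^{1/2},\quad|DJ|\le C,\quad|\partial v|\le C/J.\tag{9}$$

Since also $|\nabla d|\le C$, the region $\mathcal B$ has a *cone property* in comoving coordinates. From each of its points, a backward cone of fixed aperture stays in $\mathcal B$ until $t=0$. On that cone, $d$ is at least $c$ times the distance to the vertex. In particular, $\mathcal B$ is a uniformly Lipschitz subgraph in $(t,z)$ as well.

### A. Location of the caustic

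Stein's theorem [15] gives a linear extension operator from a Lipschitz subgraph, bounded on each $W^{j,\infty}$ in terms of $j$ and the Lipschitz constant. We use it to extend $X$ to $0\le t\le2$, with $\|X-X_{\rm ref}\|_{C^4}\le C\epsilon^{1/2}$.

For $9\le a\le11$ we can use $\omega=X/|X|$ as the angular coordinate. The radius $R(t,a,\omega)=|X|$ is $C^4$-close to $a+tV(a)$, and $J$ equals $R_a$ times a factor close to $1$. For the reference flow, $R_a=R_{aa}=0$ at $(t,a)=(1,10)$, and there
$$\frac{\partial(R_a,R_{aa})}{\partial(t,a)}={\rm diag}(-1,\,2/\kappa^2).$$
By the implicit function theorem, $R_a=R_{aa}=0$ has a nearby solution $t=t_*(\omega)$, $a=a_*(\omega)$. Put $r_*=R(t_*,a_*,\omega)$. The surface
$$\mathcal S=\{t=t_*(\omega),\ r=r_*(\omega)\}$$
is $C^2$-close to the sphere $\{t=1,\ r=10-\kappa\}$, and hence spacelike. The function $a\mapsto R(t_*,a,\omega)$ is strictly increasing. Each point of $\mathcal S$ therefore has exactly one label $z$, and $J=0$ there.

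Let $\zeta(t,r)$ be a cutoff equal to $1$ for $t\ge1/2$, $|r-10|\le1$, and to $0$ if $t\le1/4$ or $|r-10|\ge2$. Define
$$\tau=1-t+\zeta\,(t_*-1),\qquad\xi=r-10+\kappa-\zeta\,(r_*-10+\kappa).$$
Near $\mathcal S$ these are simply $t_*-t$ and $r-r_*$. We also set
$$\ell=|\tau|+|\xi|,\qquad w=\mathbf 1_{\{\tau>0\}}\,\ell^{-1}+\ell^{-2/3}.$$
We claim that on $\mathcal B$
$$\tau>-2|\xi|,\qquad d\le C\ell,\qquad\frac1J\le Cw,\qquad c\le w\le\frac C\ell\le\frac Cd.\tag{10}$$

A point with $\tau\le-2|\xi|$ lies on $\mathcal S$ or is joined to it by a past-directed radial segment of speed at most $1/2$. If the point were in $\mathcal B$, then $\mathcal B$ would meet $\mathcal S$, contradicting $J>0$. This proves the first inequality. It also gives $f_{\mathcal B}(r_*\omega)\le t_*(\omega)$, so that $d\le\tau+2|\xi|$ where $\zeta=1$. Elsewhere $\ell\ge1/3$ and $d\le2$. This proves the second inequality, and the bounds on $w$ follow.

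To bound $J$, consider first a small fixed neighborhood of $(t,a)=(1,10)$. There $-2\le R_{at}\le-1/2$, $c\le R_{aaa}\le C$ and $|R_t|\le1/4$. With $y=a-a_*$, Taylor's theorem gives
$$R_a\ge cy^2+\tfrac12\tau\quad(\tau\ge0),\qquad R_a\ge cy^2-2|\tau|,\qquad|\xi|\le\tfrac14|\tau|+C|y|^3.$$
If $\tau\ge2|\xi|$, the first bound gives $J\ge c\ell$. If $|\tau|<2|\xi|$, the third gives $|y|^3\ge c|\xi|$. The second then gives $R_a\ge c|\xi|^{2/3}-4|\xi|$, and hence $J\ge c\ell^{2/3}$.

Outside this neighborhood, $J\ge c$ wherever $\tau\ge-2|\xi|$. By compactness it suffices to check positivity for the reference flow. For that flow, $J\le0$ requires $t\,{\rm sech}^2[(a-10)/\kappa]\ge1$. This forces $t\ge1$ and $|a-10|\le\kappa$, and then $|\xi|\le2\kappa|\tau|$. These conditions are compatible with $\tau\ge-2|\xi|$ only at $(t,a)=(1,10)$. This completes the proof of (10).

### B. A weighted inequality

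Let $\tau_+=\max(\tau,0)$ and let $\tau^{1/3}$ be the real cube root. Define
$$\theta=d\,(d+\tau_+)\exp(\tau^{1/3}),\qquad\|U\|^2=\int_{\mathcal B}\theta^{2p}\,w\,|U|^2\,dt\,d^3x.$$
We write $[U]$ for the $L^2$ norm at $t=0$. We show that, for a suitable absolute $p$, every smooth solution of
$$PW=F+G/J\tag{11}$$
on $\mathcal B$ that vanishes for $r\ge21$ satisfies
$$\|W\|+\|\partial W\|+\|G/d\|\le C_p\,Q,\tag{12}$$
where
$$Q=\|DF\|+\|DG\|+[W]+[DW]+[F]+[G].$$

*Hardy inequality.* Every factor of $\theta$ decreases along the flow, so $D\log\theta\le-1/(2d)$. By (9) and (10), $D\log(wJ/d)\le C/d$. The jump of $w$ at $\tau=0$ is downward and only helps. For large $p$, the function $\Theta=\theta^{2p}wJ/d$ thus obeys $D\Theta\le-p\Theta/(2d)$. Integrating $D(\Theta|U|^2)$ over $t$ and $z$, and using $d^3x=J\,d^3z$, we get
$$\tfrac p2\|U/d\|^2\le2\|U/d\|\,\|DU\|+C_p[U]^2.$$
Therefore
$$p\,\|U/d\|\le C\|DU\|+C_p[U].\tag{13}$$
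Since $d\le2$, this also controls $\|U\|$. In particular, $\|F\|+\|G/d\|\le C_pQ$.

*Energy inequality.* The covector $dt-df_{\mathcal B}$ is causal almost everywhere on the top of $\mathcal B$. By (9), the matrix inequality $-A^\alpha\partial_\alpha d\ge-C\epsilon^{1/2}d$ then holds inside. Also $-A^\alpha\partial_\alpha\tau\ge1/2$. Using $d\le C\ell$ and $|\tau|\le\min(\ell,2)$, we find
$$-A^\alpha\partial_\alpha\log\theta\ \ge\ -C\epsilon^{1/2}+\frac{\mathbf 1_{\{\tau>0\}}}{2(d+\tau)}+\frac16|\tau|^{-2/3}\ \ge\ cw.\tag{14}$$
Now apply $D$ to (11). The commutator is $[P,D]=A^\alpha(\partial_\alpha v^i)\partial_i-(DA^\alpha)\partial_\alpha$, so (9) and (10) give
$$|PDW|\le Cw\left(|\partial W|+|DF|+|DG|+|G|/d\right).$$
Integrate the divergence of $\theta^{2p}\langle A^\alpha DW,DW\rangle$ over $\mathcal B$. The weight has integrable derivatives and vanishes on the top boundary. By (14),
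$$cp\,\|DW\|^2\le\|DW\|\left(C\|\partial W\|+C_pQ\right)+C_pQ^2.$$
Hence
$$\|DW\|\le\frac Cp\|\partial W\|+C_pQ.\tag{15}$$

*Elliptic inequality.* The commuting fields $\hat\partial_i=\partial_i-(\partial_i\tau/\partial_t\tau)\partial_t$ are tangent to the level sets of $\tau$. In terms of them,
$$P=M^0D+M^i\hat\partial_i,\qquad|M^0|\le C,\qquad M^i=\sigma^i-v^i+O(\epsilon^{1/2}).$$
For compactly supported Lipschitz $U$ on $\mathbb R^3$, the $L^2$ norms of $\sigma^i\hat\partial_iU$ and $\hat\partial U$ are equal. Since $v$ is small,
$$\|\hat\partial U\|_{L^2}\le2\|M^i\hat\partial_iU\|_{L^2}.$$
Apply this on each level set $\tau\ne0$ to $U=\theta^pw^{1/2}W$, extended by zero. No level set crosses $t=0$, because $\tau=1-t$ there. Since $\hat\partial\tau=0$, we have $|\hat\partial\log(\theta^pw^{1/2})|\le Cp/d$. Integrating over $\tau$ and using (13),
$$\|\partial W\|\le C\left(\|DW\|+p\|W/d\|+\|F\|+\|G/d\|\right)\le C\|DW\|+C_pQ.\tag{16}$$

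The constants $C$ in (15) and (16) do not depend on $p$. We fix $p$ large enough to absorb $\|\partial W\|$, and (12) follows.

### C. Derivatives with the singular part removed

Ordinary differentiation of (11) produces higher powers of $1/J$. We now construct derivatives that again satisfy an equation of the form (11), with the same operator $P$.

For $a\ge1$, define
$$n_\alpha=J\,\partial_\alpha a,\qquad Z_{\beta\alpha}=n_\beta\partial_\alpha-n_\alpha\partial_\beta,\qquad B=A^\alpha n_\alpha.$$
None of these contains $1/J$. By Cramer's rule, $n$ is a polynomial in $\nabla X$ and $\nabla a$. Written in terms of $\nabla$, the operator $Z_{\beta\alpha}$ has coefficients built from $\nabla a$ and from $J$ times the $2\times2$ minors of the inverse Jacobian matrix. By Jacobi's identity, the latter products are, up to sign, minors of $\nabla X$.

For the reference flow, $n_i=(R/a)^2z^i/a$. Also $n_0=-v^in_i$, since $Da=0$. Under (8), $n$ is therefore uniformly spacelike and $B^{-1}$ is bounded.

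Start from $W_0=\psi$. Given $PW_j=F_j+G_j/J$, define
$$H_j=B^{-1}G_j,\qquad W_{j+1,\alpha}=\partial_\alpha W_j-(\partial_\alpha a)H_j.\tag{17}$$
For $a<2$ there is no dust and $J$ is close to $1$, so there we take $H_j=0$. Three identities follow directly from (17):
$$W_{j+1,\alpha}=B^{-1}\left(A^\beta Z_{\beta\alpha}W_j+n_\alpha F_j\right),\tag{18}$$
$$A^\beta W_{j+1,\beta}=F_j,\qquad\partial_\beta W_{j+1,\alpha}-\partial_\alpha W_{j+1,\beta}=J^{-1}Z_{\beta\alpha}H_j.$$
Combining the last two gives
$$PW_{j+1,\alpha}=\partial_\alpha F_j-(\partial_\alpha A^\beta)W_{j+1,\beta}+J^{-1}A^\beta Z_{\beta\alpha}H_j.$$
Regard $F_j$ as a function of $(x,h,W_0,\dots,W_j)$ and expand $\partial_\alpha F_j$ with (17). We obtain $PW_{j+1}=F_{j+1}+G_{j+1}/J$, where
$$F_{j+1,\alpha}=\frac{\partial F_j}{\partial x^\alpha}+\frac{\partial F_j}{\partial h}\lambda_\alpha\psi+\sum_{i\le j}\frac{\partial F_j}{\partial W_i}W_{i+1,\alpha}-(\partial_\alpha A^\beta)W_{j+1,\beta},\tag{19}$$
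$$G_{j+1,\alpha}=A^\beta Z_{\beta\alpha}H_j+n_\alpha\sum_{i\le j}\frac{\partial F_j}{\partial W_i}H_i.\tag{20}$$
Comoving derivatives are recovered from the chain rule:
$$\nabla W_j=(\nabla X^\alpha)W_{j+1,\alpha}+(\nabla a)H_j,\qquad DW_j=(DX^\alpha)W_{j+1,\alpha}.\tag{21}$$

To count derivatives, let $\Xi=(h,\psi,\nabla X,\mu)$. Say that an expression has *order* $j$ if it is a sum of products of $\nabla$-derivatives of $\Xi$, with at most $j$ derivatives in each product and coefficients smooth in $(t,z,X,\Xi)$. Induction on (18)–(20) shows the following.

- $W_j$ has order $j$, and each term contains $\psi$, a derivative of $\psi$, or $\Lambda$ as a factor.
- $G_j$ and $H_j$ have order $j$, and each term contains $\mu$ or a derivative of $\mu$ as a factor.
- $F_j$ is a sum of monomials $W_{i_1}\cdots W_{i_l}$ with $i_1+\dots+i_l\le j$ and coefficients smooth in $(x,h)$. Each has $l\ge2$ or a factor $\Lambda$.

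In a product of order at most $N$, at most one factor carries more than $N/2$ derivatives. The others are bounded by (6) and (8). Consequently,
$$|W_j|\le C_N\epsilon^{1/2}\quad(j\le N/2),\qquad|DF_j|\le C_N\Big(\epsilon+\epsilon^{1/2}\sum_{i\le N}|W_i|\Big)\quad(j\le N-1).\tag{22}$$
Similarly, if $T$ has order $N-1$ and each of its terms contains $\mu$ or a derivative of $\mu$, then
$$|T|+|DT|\le C_N\,\epsilon\,(1+|Y|_N).\tag{23}$$
No derivative is lost in (23). The highest derivative of $X$ in $DT$ is $\nabla^NDX$, and $DX-DX_{\rm ref}$ is a component of $Y$.

### D. Uniform bounds

Put
$$\mathcal W=\sum_{j\le N}\|W_j\|,\qquad\mathcal Y=\sum_{j\le N}\|\nabla^jY\|.$$
Both are finite, since the solution is smooth on $\mathcal B$. Apply (12) to $W_0,\dots,W_{N-1}$, each time with the same $p$. The initial terms are at most $C_N\epsilon$ by (6). By (10) and (17), $|W_{j+1}|\le|\partial W_j|+C|G_j|/d$. Using (22), (23) and $\|1\|\le C_p$, we get
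$$\mathcal W\le C_N\left(\epsilon+\epsilon^{1/2}\mathcal W+\epsilon\,\mathcal Y\right).\tag{24}$$

Next iterate (21) to express $\nabla^j\psi$ for $1\le j\le N$. The terms containing some $H_i$ have order $j-1$ and obey (23). The others are of the form
$$W_i\,\nabla^{l_1}X\cdots\nabla^{l_i}X,\qquad l_1+\dots+l_i=j,\quad l_1,\dots,l_i\ge1.$$
If $i>N/2$, all these derivatives of $X$ are bounded. If $i\le N/2$, at most one is not, and its deviation from the reference value is multiplied by $|W_i|\le C_N\epsilon^{1/2}$. Thus
$$|\nabla^j\psi|\le C_N\Big(\epsilon+\sum_{i\le N}|W_i|+\epsilon^{1/2}|Y|_N\Big).$$

The right-hand sides of $\nabla h=(\nabla X^\alpha)\lambda_\alpha\psi$ and $D^2X=\Gamma\psi$ are linear in $\psi$. The same bound therefore holds for $\nabla^jh$ with $1\le j\le N$, and for $\nabla^jD^2X$ with $0\le j\le N$. Since $D^2X_{\rm ref}=0$, the remaining components of $Y$ are estimated by applying (13) once or twice. This gives
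$$\mathcal Y\le C_N\left(\epsilon+\mathcal W+\epsilon^{1/2}\mathcal Y\right).\tag{25}$$
For small $\epsilon$, (24) and (25) imply $\mathcal Y\le C_N\epsilon$. Since $\theta\ge cd^2$ and $wJ\ge c$,
$$\int_{\mathcal B}d^{4p}\,|Y|_N^2\,dt\,d^3z\le C_N\,\epsilon^2.\tag{26}$$

It remains to remove the weight. Take a point of $\mathcal B$ with $t\ge1/2$ and its backward cone of height $1/2$. Let $\varsigma$ be the distance to the vertex. Multiply a function $U$ by a cutoff vanishing near the base, apply Taylor's formula of order $l$ along each ray, and average over the rays. The result is
$$|U(\text{vertex})|\le C_l\sum_{i\le l}\int_{\rm cone}\varsigma^{\,l-4}\,|\nabla^iU|\,dt\,d^3z.$$
Choose $l=2p+4$ and $U=\nabla^jY$ with $j\le m$. Since $\varsigma\le Cd$, the Cauchy-Schwarz inequality and (26) give $|Y|_m\le C_N\epsilon$ at the vertex. For $t\le1/2$ this bound is contained in (6).

For small $\epsilon$, we have strictly improved (8). That assumption holds for $s=1/2$, and the supremum of $|Y|_m$ over $\mathcal B$ is continuous in $s$. It therefore holds for every $s$. As $q$ was arbitrary, (7) is proved.

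### E. The boundary of the development

Section III A used only the bound on $Y$ and the fact that the region contains the past of each of its points. It thus applies to $\Omega$ itself. From now on $\mathcal S$, $\tau$, $\xi$ and $\ell$ refer to $\Omega$. We have $\mathcal S\cap\Omega=\emptyset$, and $J\ge c\ell$ on $\Omega$.

By (7), $g$ and $\partial g$ are bounded on $\Omega$. Away from $\mathcal S$, so are the $\partial$-derivatives of $h$, $v$, $z$ and $\rho$ up to order $m-1$. Let
$$\mathcal E=\{t=f(x)<2\}$$
be the future boundary of $\Omega$ inside the slab, and put $\mathcal H=\mathcal E\setminus\mathcal S$. Given $k\ge2$, we take $N$ so large that $C^{m-2}$ data yield $C^k$ solutions in the local theory.

We first show that every $q\in\mathcal H$ is the future endpoint of a null geodesic segment in $\mathcal E$. Extend $h$, $v$ and $z$, and with them $\rho\ge0$, to a neighborhood of $q$. Solve the reduced equations with the extended fields as data on a slice $t={\rm const}$ just below $q$. The existence time is uniform, so for a close enough slice the new solution covers a neighborhood of $q$. By uniqueness it agrees with the old one in $\Omega$. For the new metric, $\Omega$ is locally a past set and $\mathcal E$ is achronal.

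Suppose that the causal past of $q$ met this slice only inside $\Omega$. The same would hold for a point $q'$ slightly above $q$. Adding $I^-(q')$ would then give a larger smooth development, which is impossible. Hence a causal curve runs to $q$ from a point of the slice outside $\Omega$. This curve lies in $\overline\Omega$, and it cannot enter the past set $\Omega$. It therefore lies in $\mathcal E$, and achronality makes it a null geodesic.

Continue this geodesic to the past in $\mathcal H$ as far as possible. Successive segments join without corners, again by achronality. Since $t\ge1/2$ on $\mathcal E$, the geodesic has a past limit in $\mathcal E$. By what was just shown, the limit is not in $\mathcal H$. Thus *every point of $\mathcal H$ lies on a null geodesic issuing from $\mathcal S$.*

The function $\tau$ decreases along future causal curves, so $\tau\le0$ on $\mathcal E$. Hence $\Omega$ contains $\{\tau>0\}$, and $\mathcal S\subset\mathcal E$. Since $f$ is continuous, $\mathcal H$ is nonempty on both sides of $\mathcal S$. The bound on light speeds places $\mathcal E$ inside $\mathcal D$.

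Now assume that initially $\rho>0$ for $|r-10|\le\kappa$. If points of $\Omega$ tend to a point of $\mathcal S$, their labels tend to its unique label $z_*$. There $J=0$ and $\mu>0$. By (4), the density and the Ricci scalar $8\pi\rho+4\Lambda$ diverge. The flow line with label $z_*$ lies in $\Omega$ for $t<t_*$, because $\Omega$ is a Lipschitz subgraph in comoving coordinates. It is a timelike geodesic that reaches $\mathcal S$ in finite proper time.

Let $q\in\mathcal H$, and let $\gamma$ be the flow line ending where a generator through $q$ begins. Any point of $\gamma$ is joined by a timelike straight segment to points of the generator close to $\mathcal S$. Therefore
$$\gamma\subset I^-(q).\tag{27}$$

No sequence in $\Omega$ that tends to $q$ can converge in $M$. If it did, (27) and global hyperbolicity would confine $\gamma$ to a compact subset of $M$, although $\rho$ is unbounded on $\gamma$. We may thus glue to $M$ a small ball around $q$, carrying the $C^k$ metric constructed above, and the result is Hausdorff. We have proved the following.

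**Theorem 1.** *For every $k\ge2$ there are $\Lambda_0>0$ and an open neighborhood $\mathcal U$ of (2) in $C^\infty(\mathcal A)$ with this property. Let $|\Lambda|<\Lambda_0$, and take any initial data whose restriction to $\mathcal A$ lies in $\mathcal U$ and has $\rho>0$ for $|r-10|\le\kappa$. Then the future boundary of $M$ contains a spacelike two-sphere $\mathcal S$, where dust geodesics end in finite proper time and the Ricci scalar diverges. A Cauchy horizon, ruled by null geodesics with past endpoints on $\mathcal S$, issues from both sides of $\mathcal S$. The spacetime has a $C^k$ Lorentzian extension across every point of this horizon.*

The hypotheses are open conditions, and they are met by data of the form (3). The singularity is thus locally naked, and strong cosmic censorship fails, on a nonempty open set of data.

## IV. GLOBAL VISIBILITY

We now follow the horizon to infinity. Let $\Lambda=3/L^2>0$. In the limit $E\to0$, the data (3) become
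$$(\bar g,K,\rho,v)=(\delta,\ \delta/L,\ 0,\ V\partial_r),\tag{28}$$
a flat slice of de Sitter space. Fix a large $k$, and take $L$ so large that $\Lambda<\Lambda_0$ and (28) lies in $\mathcal U$.

We consider data close to (28) in $C^\infty$ on the ball $r\le10L$. We require $\rho>0$ for $|r-10|\le\kappa$, and $\rho=0$ for $10.1\le r\le10L$. All limits below are taken as these data tend to (28), with $L$ fixed.

When $\rho=0$, the metric decouples from the flow. For large $L$, the localized problem with data (28) therefore has a smooth metric $g_0$ on the whole slab $0\le t\le2$. In $\mathcal D$ it is the de Sitter metric
$$g_0=-b^6dt^2+b^2dx^2,\qquad b=(1-3t/L)^{-1/3}.\tag{29}$$

Let $\Delta h$ and $\Delta\psi$ be the differences between our solution and $g_0$. They are bounded by (7), and by (5) they satisfy
$$P\Delta\psi=O(|\Delta h|+|\Delta\psi|)+G_0/J,\qquad\partial_t\Delta h=O(|\Delta h|+|\Delta\psi|).$$
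Apply the unweighted energy identity on $\Omega$. The flux through the achronal boundary has the favorable sign, and the singular source contributes at most
$$C\int|G_0|\,J^{-1}d^3x\le C\int\mu\,d^3z\longrightarrow0.$$
By Gronwall's inequality, $\Delta h\to0$ in $L^2(\Omega)$. For $t\ge5/4$ we have $\ell\ge1/5$, so the derivatives of $\Delta h$ up to order $m-1$ are uniformly bounded there. Interpolation on backward cones gives $\Delta h\to0$ in $C^{m-2}$ on $\Omega\cap\{t\ge1.4\}$.

Consider the part of $\Omega\cap\mathcal D$ where $t=3/2$ and $\xi>0$. By (10), $r>10.2$ on it, whereas the dust remains in $r<10.2$. It is therefore a vacuum region. It contains $11\le r<14$, and its inner edge lies on $\mathcal H$.

Ordinary Cauchy stability, applied to the vacuum part of the initial data, continues this slice in the same wave coordinates out to $r=9L$. Call the resulting hypersurface $\Sigma_1\subset M$. Extending $\Delta h$ across $\mathcal H$ by Stein's operator, we obtain fields on the whole ball $r<9L$. They agree with the vacuum data on $\Sigma_1$, and they tend in $C^{m-4}$ to the data induced by (29). Off $\Sigma_1$ they need not satisfy the constraints.

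We now use three properties of Friedrich's conformal field equations [16].

1. In a suitable gauge, the vacuum equations for $\varphi^{-2}\hat g$ imply a symmetric hyperbolic system for $\hat g$, $\varphi$ and auxiliary fields, which is regular at $\varphi=0$.
2. Its initial values are computed locally from finitely many derivatives of $\bar g$ and $K$.
3. Where $\varphi>0$, a solution yields a vacuum metric in the domain of dependence of any region on which the constraints hold.

De Sitter space corresponds to $\hat g=-dT^2+dx^2$ and $\varphi=-T/L$. Our slice lies at $T=T_1\approx-L$, and this solution is smooth through $T=0$. By Cauchy stability for symmetric hyperbolic systems, the extended fields give a $C^2$-close solution on a domain of dependence containing $\{T_1\le T\le L,\ r\le4L\}$. The set $\mathcal I=\{\varphi=0\}$ is a spacelike graph near $T=0$.

Call a point of $\mathcal I$ *predictable* if its causal past meets $T=T_1$ only in $\Sigma_1$. This is an open condition. Points with $r=3L$ are predictable, and the point with $r=0$ is not. Move radially inward along $\mathcal I$ from $r=3L$, and let $o$ be the first point that is not predictable.

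Every point of $I^-(o)$ is in the past of a predictable point. Hence $I^-(o)$ lies in the domain of dependence of $\Sigma_1$, and by maximality it is part of $M$. On the other hand, the closure of $I^-(o)\cap\Sigma_1$ must reach the edge of $\Sigma_1$. It cannot reach $r=9L$, so it contains a point $q\in\mathcal H$.

Take a timelike geodesic of $\hat g$ ending at $o$. It has infinite length in the physical metric, since $\varphi$ vanishes at $o$ and has bounded derivatives. Its past in $M$ contains points of $\Sigma_1$ arbitrarily close to $q$. By (27), that past contains an entire dust geodesic ending on $\mathcal S$. This proves our second result.

**Theorem 2.** *Let $\Lambda=3/L^2$ with $L$ sufficiently large. Take any initial data sufficiently close to (28) on the ball $r\le10L$, with $\rho>0$ for $|r-10|\le\kappa$ and $\rho=0$ for $10.1\le r\le10L$. Then the conclusions of Theorem 1 hold. Moreover, $M$ contains an observer of infinite proper lifetime, ending at conformal infinity, whose past contains a whole incomplete dust geodesic along which the curvature diverges.*

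In Penrose's terminology [1], a singular terminal indecomposable past set is contained in one at infinity. The singularity is globally naked.

## V. CURVATURE STRENGTH

The estimates also determine the leading part of the Riemann tensor. By (7) and (18), $W_1$ is bounded on $\Omega$. Equation (17) then shows that $\partial_\alpha\partial_\beta g$ is proportional to $n_\alpha$, up to bounded terms. By symmetry it is proportional to $n_\alpha n_\beta$, again up to bounded terms. The coefficient is fixed by the reduced Einstein equations. With $\hat n$ the unit covector along $n$, we obtain in $\Omega\cap\mathcal D$
$$\partial_\alpha\partial_\beta\,g_{\gamma\delta}=-16\pi\rho\,\hat n_\alpha\hat n_\beta\left(u_\gamma u_\delta+\tfrac12g_{\gamma\delta}\right)+O(1).$$

Use an orthonormal frame whose zeroth and first vectors are $u$ and $\hat n$. Since the Christoffel symbols are bounded,
$$R_{1010},\ R_{1212},\ R_{1313}\ =\ 4\pi\rho+O(1),\tag{30}$$
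and all other independent components are bounded.

On $\mathcal S$, $DJ$ is close to $-1$. Along a dust geodesic ending there, $\rho$ is therefore asymptotic to a positive constant divided by the remaining proper time. The integral of $R_{\alpha\beta}u^\alpha u^\beta$ along the geodesic diverges, while the double integral of the absolute value of each tidal component converges.

Clarke and Królak [17] showed that the first property implies Królak's strong curvature condition and that the second excludes Tipler's. Along the dust geodesics, the singularity is Królak strong and Tipler weak.

### A. Weyl curvature

Let $\mathcal R$ be the Ricci scalar, $\mathcal K$ the Kretschmann scalar and $\mathcal C=C_{\alpha\beta\gamma\delta}C^{\alpha\beta\gamma\delta}$. Near $\mathcal S$, Eq. (30) gives
$$\mathcal K=12(4\pi\rho)^2+O(\rho),\qquad R_{\alpha\beta}R^{\alpha\beta}=(8\pi\rho)^2+O(\rho).$$
Since $\mathcal C=\mathcal K-2R_{\alpha\beta}R^{\alpha\beta}+\mathcal R^2/3$, it follows that
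$$\frac{\mathcal K}{\mathcal R^2}\to3,\qquad\frac{\mathcal C}{\mathcal R^2}\to\frac43.\tag{31}$$
These limits hold for all the data of Theorem 1 and along every approach to $\mathcal S$ in $\overline\Omega$, including the generators of the horizon. The ratio $\mathcal C/\mathcal R$ diverges, as it does at the central singularity in [5]. Compared at equal dimension, the Weyl and Ricci curvatures are of the same size.

## VI. CONCLUSIONS

Dust with a cosmological constant forms locally naked curvature singularities from an open set of smooth initial data. For $\Lambda>0$ they are globally naked for an open set of bounded clouds. The perturbations may carry vorticity and gravitational radiation. The genericity of naked singularities, established in [5] within a spherical family, thus holds for dust in the sense of openness in the full space of data.

The result has limits. The dust is initially dilute, and the open set depends on the differentiability $k$ required at the horizon. We have not shown that the extension beyond the horizon solves the field equations. The singularity is Tipler weak, and the spherical results of [7] suggest that it may admit a continuation as a weak solution. It is also caused by a breakdown that dust undergoes even in flat space. It therefore does not contradict formulations of cosmic censorship that exclude such matter [18], and it shows that genericity alone cannot replace that exclusion. The nonlinear stability of the central singularity remains open.
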